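\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{assump}[thm]{Assumption}
\newtheorem*{notation*}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\VR}{V_R}
\newcommand{\tm}{t_{\max}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\title[Geometric decomposition via renormalized volume]{Geometric decomposition of 3-manifolds with boundary via renormalized volume}
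\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the long time behavior of the Weil-Petersson gradient flow of the renormalized volume for all convex cocompact hyperbolic $3$-manifolds.
The flow becomes singular in finite time if and only if the boundary is compressible.
Otherwise it converges, without surgery, to the decomposition of the manifold into Fuchsian windows and acylindrical pieces with totally geodesic boundary.
This proves the window frame conjecture of Bridgeman-Brock-Bromberg.
The key is a sharp inequality for the Schwarzian derivatives of two disjoint invariant domains.
The inequality also shows that gradient flows of length functions contract the renormalized volume of quasi-Fuchsian manifolds.
\end{abstract}
\maketitle

\section{Introduction}
Let $N$ be a compact connected oriented $3$-manifold whose interior admits a convex cocompact hyperbolic metric, and whose boundary is a non-empty union of surfaces of genus $\geq2$.
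Each point $X$ of the Teichm\"uller space $\T(\partial N)$ is the conformal boundary of such a metric, denoted $M(X)$.
The volume of $M(X)$ is infinite, but its {\em renormalized volume} (see \cite{KS,TT}) is finite and defines a smooth function
$$\VR:\T(\partial N)\to\R .$$
Its gradient flow with respect to the Weil-Petersson (WP) metric,
\begin{equation}\label{eq.flow}
\dot X_t=-\nabla\VR(X_t),\qquad 0\le t<\tm,
\end{equation}
is a canonical way of simplifying a hyperbolic structure.
Here $[0,\tm)$ is the maximal interval of existence.
The purpose of this paper is to find where the flow goes.

Let us recall what is known.
For $N=S\times[0,1]$ the renormalized volume is a function $\VR(X,Y)$ of two points of $\T(S)$, and it resembles a distance in several ways \cite{Sch}.
Masai \cite{Masai} used it to construct a compactification of $\T(S)$ and a distance $d_R$.
In his work the gradient flow of $\VR(\cdot,Y)$ plays the role of the direction toward $Y$.
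This is justified by a theorem of Bridgeman-Bromberg-Vargas Pallete \cite{BBP}: on a Bers slice, and also when $N$ is acylindrical, every flow line converges to the structure whose convex core has totally geodesic boundary.
The flow itself was introduced by Bridgeman-Brock-Bromberg \cite{BBB1}.
They observed that $\tm=\infty$ when $\partial N$ is incompressible, and in \cite{BBB2} they proved the convergence above for a flow with surgeries.

If $N$ contains essential disks or annuli, then in general $\VR$ has no critical point.
Bridgeman-Brock-Bromberg conjectured that the flow finds these disks or annuli by making their boundaries short, and expected that no surgery is needed.
For incompressible $\partial N$ they conjectured more precisely that the length in $M(X_t)$ of a simple closed curve on $\partial N$ tends to zero if and only if the curve belongs to the {\em window frame} \cite[\S1.3]{BBB2}.
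The window frame $\F$ is the multicurve on $\partial N$ which bounds the annuli of the Jaco-Shalen-Johannson decomposition.
These annuli cut $N$ into solid tori, interval bundles (the {\em windows}) and acylindrical pieces, see \S\ref{sec.window}.
As far as we know, the conjecture was open unless $N$ is acylindrical, even for $N=S\times[0,1]$.

Our first result concerns disks.
A {\em meridian} is an essential simple closed curve on $\partial N$ which is null-homotopic in $N$.
We write $\ell_\alpha(X)$ and $L_\alpha(X)$ for the lengths of a curve $\alpha$ in $X$ and in $M(X)$ respectively.

\begin{thm}\label{thm.disk}
For every flow line, $\tm<\infty$ if and only if $\partial N$ is compressible.
In that case there is a meridian $\alpha$ with $\ell_\alpha(X_t)\sim2\pi\sqrt{\tm-t}$ as $t\to\tm$.
\end{thm}

For $\alpha\in\F$, take an element of $\pi_1(N)$ representing $\alpha$.
Let $k(\alpha)\geq2$ be the number of boundary components of the universal cover of $N$ which are preserved by a non-trivial power of this element.
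The main result is the following. Item (2) is the window frame conjecture.

\begin{thm}\label{thm.main}
Suppose that $\partial N$ is incompressible. Then every flow line has the following properties as $t\to\infty$.
\begin{enumerate}
\item $X_t$ converges in the WP completion of $\T(\partial N)$ to a noded surface whose nodes are exactly the curves of $\F$.
\item For an essential simple closed curve $\alpha$ on $\partial N$, we have $L_\alpha(X_t)\to0$ if and only if $\alpha\in\F$.
\item Up to conjugation, the holonomy of each acylindrical piece converges to that of its finite volume metric with totally geodesic boundary. The holonomy of each window surface converges to a Fuchsian group of finite coarea.
\item $\VR(X_t)\to\inf\VR$.
\item Let $\alpha\in\F$. If $k(\alpha)\geq3$, then $\frac1t\log\ell_\alpha(X_t)\to-\frac12+\frac{2}{k(\alpha)^2}$. If $k(\alpha)=2$, then $t\,\ell_\alpha(X_t)$ eventually lies between two positive constants.
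\end{enumerate}
\end{thm}

By \cite{BBB1} and the work of Storm \cite{Storm}, the infimum in (4) is the total volume of the acylindrical pieces.
The picture is thus similar to that of the Ricci flow on closed $3$-manifolds, with disks and annuli in place of spheres and tori.

The main difficulty comes from the windows.
They are flexible: $\VR$ is asymptotically constant along their Teichm\"uller spaces, so a flow line might drift or degenerate there very slowly.
We rule this out by an exact monotonicity formula.

\begin{thm}\label{thm.mono}
Suppose that $\partial N$ is incompressible, and let $\alpha,\alpha'$ be the two ends of an essential, possibly singular, annulus in $N$. Then
$$\langle\nabla\VR,\nabla(\ell_\alpha+\ell_{\alpha'})\rangle_{\mathrm{WP}}\geq0$$
at every point of $\T(\partial N)$. In particular, $\ell_\alpha+\ell_{\alpha'}$ is non-increasing along \eqref{eq.flow}.
\end{thm}

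Masai asked whether his distance $d_R$ is CAT(0) \cite[\S8]{Masai}.
We do not answer this question.
However, it turns out that $\VR$ itself has two properties which are typical of non-positive curvature.

\begin{coro}\label{coro.qf}
Let $S$ be a closed surface of genus $\geq 2$ and $X,Y\in\T(S)$.
\begin{enumerate}
\item Let $\Phi_s$ be the downward WP gradient flow on $\T(S)$ of a positive linear combination of length functions of closed curves. Then $\VR(\Phi_sX,\Phi_sY)$ is non-increasing in $s$.
\item The flow line of $\VR$ starting at $(X,Y)$ converges to a Fuchsian point $(Z,Z)$, and $2\ell_\alpha(Z)\le\ell_\alpha(X)+\ell_\alpha(Y)$ for every closed curve $\alpha$.
\end{enumerate}
\end{coro}

Near the diagonal, $\VR$ agrees to second order with a multiple of the squared WP distance \cite{KS}.
Hence (1) is a global version of the convexity of length functions due to Wolpert \cite{Wol}.

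\subsection{Short curves and sectors}
A simple model explains the number $k(\alpha)$.
Suppose that an element $\gamma$ of the Kleinian group preserves $k$ components of the domain of discontinuity, and is very short on each of them.
Seen from the axis of $\gamma$, these components look like $k$ spiraling sectors which almost fill the sphere.
The flow unwinds the spirals and equalizes the angles.
A sector of angle $2\pi/k$ is uniformized by $z^{2/k}$, whose Schwarzian derivative is $(\frac12-\frac2{k^2})dz^2/z^2$.
The coefficient $\frac12-\frac2{k^2}$ is the rate at which the curve shrinks.

So the curve grows if $k=1$, and is pinched exponentially fast if $k\geq3$.
The case $k=1$ is the limiting model found in \cite{BBP}, and our analysis of short curves extends their idea.
For $k=2$ the model predicts nothing, and indeed both outcomes occur: curves of the frame are pinched, while curves inside a window are not.
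This is where we need Theorem \ref{thm.mono}.

\subsection{Organization of the paper}
In \S\ref{sec.ineq} we prove the inequality for univalent functions behind Theorem \ref{thm.mono}.
That section uses no $3$-dimensional geometry, and readers who accept Theorem \ref{thm.two} may skip its proof.
In \S\ref{sec.pre} we collect known facts.
Theorem \ref{thm.mono} is deduced in \S\ref{sec.mono}.
In \S\ref{sec.short} we follow short curves along the flow and prove Theorem \ref{thm.disk}.
Theorem \ref{thm.main} is proved in \S\ref{sec.main}, and \S\ref{sec.q} lists some questions.

\section{Schwarzian derivatives of disjoint invariant domains}\label{sec.ineq}
Let $Sf=(f''/f')'-\frac12(f''/f')^2$ be the Schwarzian derivative, and let $\mathbb S$ be the strip $\{z=x+iy:|y|<\pi/2\}$.

\begin{thm}\label{thm.two}
Let $|\kappa|>1$ and $\ell_1,\ell_2>0$. Let $f_1,f_2:\mathbb S\to\C^*$ be univalent maps with disjoint images such that $f_j(z+\ell_j)=\kappa f_j(z)$. Then
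$$\sum_{j=1}^2\int_0^{\ell_j}\re\Big(Sf_j(x)+\frac12\Big)dx\geq0.$$
\end{thm}

Equality holds for $f_1=e^z$ and $f_2=-e^z$.
The setting is that of the length inequality of Bers \cite{Bers}.
As in the work of Bergman-Schiffer \cite{BS} on the Grunsky inequalities, we read off $Sf$ from a Green function.
We then express the integral as a trace of reflection operators.
Similar expressions appear in the scattering approach to Casimir forces \cite{KK}, and Dirichlet-to-Neumann operators are related to the Loewner energy in \cite{Wang}.
No result of these papers is needed below.

\subsection{A trace inequality}
\begin{lem}\label{lem.trace}
Let $H$ be a self-adjoint operator with an orthonormal eigenbasis $(e_i)$ and eigenvalues $0<\xi_1\le\xi_2\le\cdots$, where $\sum\xi_ie^{-\pi\xi_i}<\infty$. Put $E=e^{-\pi H}$.
If $\|U\|\le1$ and $\langle Ue_i,e_i\rangle=0$ for all $i$, then
$$\re\tr\big(HEU(1-EU)^{-1}\big)\le\sum_i\frac{\xi_i}{e^{2\pi\xi_i}-1}.$$
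\end{lem}
\begin{proof}
Put $A=\operatorname{artanh}E$ and $B=HE(1-E^2)^{-1}$.
These are positive trace class operators.
Their eigenvalues $a_i=\operatorname{artanh}e^{-\pi\xi_i}$ and $b_i=\xi_i/(2\sinh\pi\xi_i)$ are both non-increasing in $i$.
For $0\le s\le1$ let
$$N_s=\cosh(sA)U-\sinh(sA),\qquad D_s=\cosh(sA)-\sinh(sA)U.$$
The operator $D_s$ is invertible, and $\|D_sv\|^2-\|N_sv\|^2=\|v\|^2-\|Uv\|^2\geq0$.
Hence $K_s=N_sD_s^{-1}$ has norm at most $1$.
From $\dot N_s=-AD_s$ and $\dot D_s=-AN_s$ we get $\dot K_s=-A+K_sAK_s$.
Writing $K_{ij}$ for the entries of $K_s$, we obtain
$$\frac d{ds}\re\tr(BK_s)\le-\sum_ia_ib_i+\sum_{i,j}b_ia_j|K_{ij}K_{ji}|.$$
By the Cauchy-Schwarz inequality, all row and column sums of $(|K_{ij}K_{ji}|)$ are at most $1$.
As both sequences are non-increasing, the right hand side is $\le0$ by the rearrangement inequality.
Therefore $\re\tr(BK_1)\le\re\tr(BU)=0$.

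Finally, $K_1$ is conjugate by $\cosh A$, which commutes with $B$, to
$$(U-E)(1-EU)^{-1}=(1-E^2)U(1-EU)^{-1}-E.$$
Thus $\tr(BK_1)=\tr(HEU(1-EU)^{-1})-\tr(HE^2(1-E^2)^{-1})$, and the lemma follows.
\end{proof}

\subsection{Green functions on the quotient torus}
Let $f_1,f_2$ be as in Theorem \ref{thm.two}, and let $T$ be the torus $\C^*/(p\sim\kappa p)$.The maps $f_j$ embed the cylinders $\mathbb S/\ell_j\Z$ disjointly in $T$.
The union $\alpha$ of the two core circles cuts $T$ into two annuli $T_+$ and $T_-$.
After reversing the sign of $y$ on one of the cylinders, we obtain coordinates $(x,y)\in\alpha\times(-\pi/2,\pi/2)$ in which $\{\pm y>0\}\subset T_\pm$.

Fix $\vartheta\in(0,2\pi)$, and call a function $u$ on $\C^*$ {\em twisted} if $u(\kappa p)=e^{i\vartheta}u(p)$.
Twisted functions are the sections of a flat unitary line bundle on $T$.
The Laplacian of this bundle is invertible.
Let $G_\vartheta$ be its Green function, with singularity $-\frac1{2\pi}\log|p-p'|$.
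Let $\mathcal H$ be the space of twisted $L^2$ functions on $\alpha$, and put $H=|\partial_x|$ and $E=e^{-\pi H}$.
The eigenvalues of $H$ are
\begin{equation}\label{eq.spec}
|\vartheta+2\pi n|/\ell_j\qquad(n\in\Z,\ j=1,2).
\end{equation}
Let $G_\vartheta^0$ be the twisted Green function of $\alpha\times\R$.
For fixed heights $y,y'$ it is the kernel of the operator $e^{-|y-y'|H}(2H)^{-1}$ on $\mathcal H$.
The difference $G_\vartheta-G_\vartheta^0$ is smooth near $\alpha\times\alpha$, and we define
$$\Theta(\vartheta)=\int_\alpha(\partial_x\partial_{x'}-\partial_y\partial_{y'})(G_\vartheta-G_\vartheta^0)\Big|_{x'=x,\ y=y'=0}\,dx .$$
We compute $\Theta$ in two ways.

\begin{lem}\label{lem.average}
We have $\displaystyle\frac1{2\pi}\int_0^{2\pi}\Theta(\vartheta)d\vartheta=-\frac1{6\pi}\sum_j\int_0^{\ell_j}\re Sf_j(x)dx$.
\end{lem}
\begin{proof}
In the coordinate $p$ of $\C^*$, and in the coordinate $z$ of the $j$-th cylinder,
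$$\partial_p\partial_{p'}G_\vartheta=-\frac1{4\pi}\sum_{n\in\Z}\frac{e^{-in\vartheta}\kappa^n}{(\kappa^np-p')^2},\qquad
\partial_z\partial_{z'}G^0_\vartheta=-\frac1{4\pi}\sum_{n\in\Z}\frac{e^{-in\vartheta}}{(z+n\ell_j-z')^2}.$$
Indeed, both sides of each formula are twisted meromorphic $1$-forms in the first variable, with the same principal parts.
Their difference is $dp/p$ (resp.\ $dz$) times a bounded twisted holomorphic function.
Such a function is constant, and so it vanishes because $e^{i\vartheta}\neq1$.
The same formulas hold for the antiholomorphic derivatives, with everything but the factors $e^{-in\vartheta}$ conjugated.

The series converge absolutely, and averaging over $\vartheta$ leaves only the terms with $n=0$.
Hence the average of $\partial_z\partial_{z'}(G_\vartheta-G_\vartheta^0)$ is
$$-\frac1{4\pi}\left(\frac{f_j'(z)f_j'(z')}{(f_j(z)-f_j(z'))^2}-\frac1{(z-z')^2}\right),$$
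which equals $-Sf_j(z)/(24\pi)$ on the diagonal.
We conclude by the identity $\partial_x\partial_{x'}-\partial_y\partial_{y'}=2(\partial_z\partial_{z'}+\partial_{\bar z}\partial_{\bar z'})$.
\end{proof}

Below we also let $H$ and $E$ act diagonally on $\mathcal H\oplus\mathcal H$.

\begin{lem}\label{lem.scatter}
There are operators $U_\pm$ on $\mathcal H$ of norm at most $1$ such that
$$\Theta(\vartheta)=\tr\big(HEU(1-EU)^{-1}\big),\qquad U=\begin{pmatrix}0&U_-\\U_+&0\end{pmatrix}.$$
\end{lem}
\begin{proof}
Let $P_\pm$ be the Dirichlet-to-Neumann operator of $T_\pm$.
Thus $\langle P_\pm v,v\rangle$ is the least Dirichlet energy of a twisted extension of $v$ to $T_\pm$.
We get a lower bound by counting only the energy in $\{0<\pm y<\pi/2\}$, and an upper bound by using extensions supported in $\{0\le\pm y<\pi/2\}$.
By separation of variables these bounds are
$$H\tanh(\pi H/2)\le P_\pm\le H\coth(\pi H/2).$$
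In other words $2(1+E)^{-1}\le1+H^{-1/2}P_\pm H^{-1/2}\le2(1-E)^{-1}$.
Taking inverses, we see that the self-adjoint operator $2(1+H^{-1/2}P_\pm H^{-1/2})^{-1}-1$ lies between $-E$ and $E$.
So it equals $E^{1/2}U_\pm E^{1/2}$ with $\|U_\pm\|\le1$.
Put
$$R_\pm=H^{-1/2}E^{1/2}U_\pm E^{1/2}H^{1/2},\qquad R=\begin{pmatrix}0&R_-\\R_+&0\end{pmatrix}.$$
Then $P_\pm(1+R_\pm)=H(1-R_\pm)$. Also $1-R$ is invertible, since $\|E\|<1$.

For $v_\pm\in E^{1/2}\mathcal H$, consider the harmonic functions
$$u_\pm=(e^{\mp yH}+e^{\pm yH}R_\pm)v_\pm\qquad(|y|<\pi/2).$$
They satisfy $\mp\partial_yu_\pm=P_\pm u_\pm$ on $\alpha$.
By uniqueness for the Cauchy problem, $u_\pm$ extends harmonically over $T_\pm$.
Now let $v$ be an eigenfunction of $H$, let $|y'|<\pi/2$, and choose
$$\binom{v_+}{v_-}=(1-R)^{-1}\binom{e^{y'H}}{e^{-y'H}}(2H)^{-1}v.$$
Then $u_+-u_-=-H^{-1}\sinh((y-y')H)v$.
Hence, gluing $u_+$ and $u_-$ along $\{y=y'\}$, we obtain the solution on $T$ of $-\Delta u=v\,\delta(y-y')$.
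It follows that, for fixed $y$ and $y'$, the function $G_\vartheta-G^0_\vartheta$ is the kernel of the smoothing operator
$$\begin{pmatrix}e^{-yH}&e^{yH}\end{pmatrix}R(1-R)^{-1}\binom{e^{y'H}}{e^{-y'H}}(2H)^{-1}.$$
Under the trace, $\partial_x\partial_{x'}$ acts as multiplication by $H^2$.
The operator $-\partial_y\partial_{y'}$ acts as $H^2$ on the two diagonal blocks of $R(1-R)^{-1}$, and as $-H^2$ on the other two.
Therefore $\Theta(\vartheta)=\tr(HR(1-R)^{-1})$.
In an eigenbasis of $H$, the operators $R(1-R)^{-1}$ and $EU(1-EU)^{-1}$ have the same diagonal entries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.two}]
The operator $U$ of Lemma \ref{lem.scatter} has zero diagonal, so Lemma \ref{lem.trace} applies on $\mathcal H\oplus\mathcal H$.
Using \eqref{eq.spec} and $\int_0^\infty\xi(e^{2\pi\xi}-1)^{-1}d\xi=1/24$, we get
$$\frac1{2\pi}\int_0^{2\pi}\re\Theta(\vartheta)d\vartheta\le2(\ell_1+\ell_2)\int_\R\frac{|\xi|}{e^{2\pi|\xi|}-1}\frac{d\xi}{2\pi}=\frac{\ell_1+\ell_2}{12\pi}.$$
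By Lemma \ref{lem.average}, this is the required inequality.
\end{proof}

\begin{rmk}
Two domains are needed so that $\alpha$ separates $T$, which makes the diagonal of $U$ vanish.
For a single domain the integral can be negative, as $f(z)=e^{2z}$ shows.
\end{rmk}

\section{Preliminaries for Teichm\"uller theory and Kleinian groups}\label{sec.pre}
\subsection{Quadratic differentials and collars}
Let $X\in\T(\partial N)$ have hyperbolic metric $\rho|dz|$, and let $q$ be a holomorphic quadratic differential on $X$.
Its pointwise norm is $\|q(z)\|=|q(z)|/\rho(z)^2$.
We write $\|q\|_\infty$ and $\|q\|_2$ for the supremum and the $L^2$ norm of this function.

\begin{notation*}
For a closed geodesic $\alpha$, parametrized by arc length, put
$$m_\alpha=\frac{\pi}{\ell_\alpha},\qquad a_\alpha=\frac1{\ell_\alpha}\int_\alpha q(\dot\alpha,\dot\alpha)\,ds .$$
\end{notation*}

The annular cover associated to $\alpha$ is $\{x+iy:x\in\R/\Z,\ |y|<m_\alpha/2\}$, with $\rho=\ell_\alpha/\cos(\ell_\alpha y)$.
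Here $1/\cos(\ell_\alpha y)=\cosh d(z,\alpha)$.
We put $h=m_\alpha/2-|y|$.
By the collar lemma \cite[Chapter 4]{Buser}, if $\alpha$ is simple then the {\em collar} $\mathcal C_\alpha=\{h>1/2\}$ embeds in $X$, and disjoint simple geodesics have disjoint collars.
Primitive closed geodesics with $m_\alpha\geq10$ are simple and pairwise disjoint.
The next estimate is standard.

\begin{lem}\label{lem.collar}
Given $m_0\geq10$, there is $C$ such that every simple closed geodesic with $m_\alpha\geq m_0$ satisfies
$$|a_\alpha|^2\le Cm_\alpha\|q\|_2^2,\qquad\|q(z)\|\le\frac{|a_\alpha|}{\cosh^2d(z,\alpha)}+C\|q\|_2\quad(z\in\mathcal C_\alpha),$$
and $\|q(z)\|\le C\|q\|_2$ outside these collars.
\end{lem}
\begin{proof}
Outside the parts $\{h>2\}$ of these collars, the injectivity radius is bounded below.
There $\|q(z)\|\le C\|q\|_2$ by the mean value inequality.
In a collar, the constant Fourier coefficient of $q(z)$ is $a_\alpha\ell_\alpha^2$, and Parseval's formula gives the first inequality.
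On $\{h=1\}$ we have $|q(z)|\le C\|q\|_2$.
Hence the other Fourier modes have sum $O(e^{-2\pi h}\|q\|_2)$ on $\{h\geq2\}$.
Since $\rho^{-2}\le h^2$, the second inequality follows.
\end{proof}

By Masur \cite{Masur}, the WP completion of $\T(\partial N)$ is the space of marked noded surfaces.
Convergence to a surface with given nodes is described in Fenchel-Nielsen coordinates for a pants decomposition containing the nodes.
It means that the lengths of the nodes tend to zero, and that the lengths and twists of the other curves converge, the lengths to positive limits.

\subsection{Schwarzian derivatives and renormalized volume}
Write $M(X)=\HH^3/\Gamma$, and let $\Omega$ and $\Lambda$ be the domain of discontinuity and the limit set of $\Gamma$.
The boundary $\partial N$ is incompressible if and only if all components of $\Omega$ are simply connected.

\begin{notation*}
From now on, $q=q(X)$ is the holomorphic quadratic differential on $X$ given by the Schwarzian derivatives of the universal covering maps from the upper half plane $\HH$ to the components of $\Omega$.
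The numbers $a_\alpha$ refer to this $q$.
\end{notation*}

\begin{thm}[\cite{Nehari,AW}]\label{thm.Nehari}
If $\partial N$ is incompressible, then $\|q\|_\infty\le3/2$.
If $\|q\|_\infty\le\delta<1/2$, then the covering maps extend to equivariant $K$-quasiconformal homeomorphisms of the sphere, where $K=\frac{1+2\delta}{1-2\delta}$.
In that case $\partial N$ is incompressible, and $K^{-1}\ell_\alpha\le L_\alpha\le K\ell_\alpha$ for all closed curves $\alpha$.
\end{thm}

We need only two facts about $\VR$. The first is its differential.

\begin{thm}[{\cite{TT,KS}, see \cite[Theorem 1.1]{BBB2}}]
For a Beltrami differential $\mu$ on $X$, we have $d\VR(\mu)=\re\int_Xq\mu$.
\end{thm}

We normalize the WP metric so that its dual norm is $\|\cdot\|_2$.
Then the velocity of \eqref{eq.flow} is $\mu=-\bar q/\rho^2$, and its Teichm\"uller norm is at most $\|q\|_\infty$.
A flow line is represented by hyperbolic metrics $g_t$ on $\partial N$ with $\dot g_t=-2\re q$, which all have the same area form (see \cite{Tromba}).
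Along the flow we therefore have
\begin{equation}\label{eq.var}
\frac d{dt}\VR=-\|q\|_2^2,\qquad\frac d{dt}\log\ell_\alpha=-\re a_\alpha .
\end{equation}

The second fact compares $\VR$ with the volume $V_C$ of the convex core.

\begin{thm}[\cite{KM,BC1,BC2}]\label{thm.BC}
Given $\epsilon>0$, there is $C=C(\epsilon,\partial N)$ with the following property.
If $\Omega$ has no closed hyperbolic geodesic of length less than $\epsilon$, then $\|q\|_\infty$, the length of the bending lamination, and $|\VR-V_C|$ are at most $C$.
\end{thm}

The volume of the $1$-neighborhood of the convex core exceeds $V_C$ by a linear combination of $|\chi(\partial N)|$ and the bending length.
So under the same hypothesis it is at most $\VR+C$, for a larger $C$.

\subsection{Windows and acylindrical pieces}\label{sec.window}
Suppose that $\partial N$ is incompressible.
Closed curves $\alpha,\alpha'$ on $\partial N$ are the ends of an essential singular annulus precisely when some non-trivial $\gamma\in\Gamma$ preserves two distinct components of $\Omega$, and represents $\alpha$ on the first and $\alpha'$ on the second.
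We then say that $\alpha$ and $\alpha'$ are {\em joined}.

The characteristic submanifold of Jaco-Shalen and Johannson \cite{JS,Joh} is a union of solid tori and interval bundles, whose frontier consists of essential annuli.
The {\em window frame} $\F$ is the multicurve formed by the isotopy classes of the ends of these annuli.
It is empty if $N$ is acylindrical or is an interval bundle over a closed surface.
A component of $\partial N\setminus\F$ which lies on an interval bundle is called a {\em window surface}.
We use the following standard properties, see \cite{CM,Thu,Storm}.
\begin{enumerate}
\item[(W1)] If a closed curve is joined to some closed curve, then it is homotopic into $\F$ or into a window surface. In particular its geodesic does not cross $\F$.
\item[(W2)] Each curve of $\F$ is joined to a curve of $\F$. Exchanging the endpoints of the fibers gives an orientation reversing involution $\iota$ of the union of the window surfaces, and each essential closed curve $\alpha$ there is joined to $\iota\alpha$.
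\item[(W3)] The other components of $\partial N\setminus\F$ are the components of $\partial_0G=G\cap\partial N$, where $G$ ranges over the {\em acylindrical pieces} of the complement of the characteristic submanifold. The interior of the double $DG$ along $\partial_0G$ has a hyperbolic metric of finite volume, in which $\partial_0G$ is totally geodesic.
\end{enumerate}

\begin{thm}[Thurston \cite{Thu}, Morgan-Shalen \cite{MS}]\label{thm.bounded}
Let $G$ be an acylindrical piece.
The restrictions to $\pi_1(G)$ of the holonomies of $M(X)$, for $X\in\T(\partial N)$, form a relatively compact set of representations up to conjugation.
\end{thm}

\section{Monotonicity of lengths via renormalized volume}\label{sec.mono}
\begin{proof}[Proof of Theorem \ref{thm.mono}]
Let $\gamma$ preserve distinct components $\Omega_1,\Omega_2$, on which it represents $\alpha,\alpha'$.
Conjugate so that $\gamma(p)=\kappa p$ with $|\kappa|>1$.
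Choose Riemann maps $f_j:\mathbb S\to\Omega_j$ which conjugate the translations by $\ell_1=\ell_\alpha$ and $\ell_2=\ell_{\alpha'}$ to $\gamma$.
The real axis of $\mathbb S$ is a geodesic with arc length parameter $x$.
As $ie^z$ maps $\mathbb S$ to $\HH$ and has Schwarzian derivative $-1/2$, we have $q=(Sf_j+\frac12)dz^2$.
By \eqref{eq.var} and Theorem \ref{thm.two},
$$\langle\nabla\VR,\nabla(\ell_\alpha+\ell_{\alpha'})\rangle_{\mathrm{WP}}=\ell_\alpha\re a_\alpha+\ell_{\alpha'}\re a_{\alpha'}\geq0 .$$
This proves the theorem.
\end{proof}

In $S\times[0,1]$ the two copies of any essential closed curve are joined.
The inner product above is also minus the derivative of $\VR$ along the downward gradient flow of $\ell_\alpha+\ell_{\alpha'}$.
This proves Corollary \ref{coro.qf} (1).

\section{Short curves along the flow}\label{sec.short}
In this section $\partial N$ may be compressible.

\subsection{The Schwarzian derivative in a collar}
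Let $\alpha$ be a simple closed geodesic with $m_\alpha\geq10$.
Let $f$ be the covering map from the strip $\{h>1/2\}\subset\C$ onto a lift of $\mathcal C_\alpha$ to $\Omega$.
If $\alpha$ is a meridian, this lift is an annulus, and we normalize so that it separates $0$ from $\infty$.
Otherwise $f$ is injective and $f(z+1)=\gamma f(z)$ for a loxodromic $\gamma\in\Gamma$.
We then normalize so that $\gamma(p)=\kappa p$ with $|\kappa|>1$.

\begin{notation*}
We put $\LL=\int_0^1(f'/f)\,dx$ and $w=2\pi/\LL$.
\end{notation*}

For a meridian, $\LL=\pm2\pi i$.
Otherwise $e^{\LL}=\kappa$, and the coordinate $\zeta=\LL^{-1}\log p$ identifies $\C^*/\langle\gamma\rangle$ with the torus
$$T=\C/(\Z+iw\Z)$$
of area $\re w$.
The collar, whose modulus is $m_\alpha-1$, embeds in $T$ in the class of the period $1$.
Hence $\re w\geq m_\alpha-1$ by the length-area inequality.
In both cases $|\LL|\le2\pi$.

\begin{lem}\label{lem.model}
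Let $\varphi=\LL^{-1}\log f$. With universal constants, $\varphi'=1+O(e^{-2\pi h})$ on $\{h\geq2\}$, and
\begin{equation}\label{eq.model}
a_\alpha=\frac12-\frac{\LL^2}{2\ell_\alpha^2}+O(e^{-m_\alpha})=\frac12-\frac{2m_\alpha^2}{w^2}+O(e^{-m_\alpha}).
\end{equation}
\end{lem}
\begin{proof}
The map $\varphi$ is univalent on the strip, and $\varphi(z+1)=\varphi(z)+1$.
By Koebe's theorem, $|\varphi''/\varphi'|\le4/(h-\frac12)$.
The mean of the periodic function $\varphi''/\varphi'$ lies in $2\pi i\Z$, so it is zero by this bound on the real axis.
Fourier expansion now gives $\varphi''/\varphi'=O(e^{-2\pi h})$ and $S\varphi=O(e^{-2\pi h})$ on $\{h\geq2\}$.
As $\varphi'$ has mean $1$ on every horizontal line, the first claim follows.
By the chain rule, $q=(S\varphi-\frac12\LL^2\varphi'^2+\frac12\ell_\alpha^2)dz^2$.
Integrating over the core, where $h=m_\alpha/2$, we get \eqref{eq.model} with error $O(m_\alpha^2e^{-\pi m_\alpha})$.
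\end{proof}

Fix $R_0\geq1$ such that $4/R_0$ is less than the Margulis constant of $\HH^3$.
Fix also a universal $m_0\geq\max\{10,\,2\pi R_0+1\}$ such that the error in \eqref{eq.model} is at most $1/8$ whenever $m_\alpha\geq m_0$.

\begin{defi}
A simple closed geodesic $\alpha$ is {\em short} if $m_\alpha\geq m_0$.
\end{defi}

\begin{prop}\label{prop.meridian}
If a meridian is short at some time, then $\tm<\infty$, and some meridian $\alpha$ satisfies $\ell_\alpha(X_t)\sim2\pi\sqrt{\tm-t}$.
If no meridian is ever short, then $\tm=\infty$.
\end{prop}
\begin{proof}
Since $\Gamma$ is torsion free, a closed geodesic of $\Omega$ of length at most $\pi/m_0$ covers a short meridian.
So as long as the lengths of meridians are bounded below, Theorem \ref{thm.BC} bounds the Teichm\"uller speed of the flow line.
The flow line can then be continued, because the Teichm\"uller metric is complete.
This proves the second claim.

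For a short meridian, \eqref{eq.var} and \eqref{eq.model} give
$$-4\pi^2-2\ell_\alpha^2\le\frac d{dt}\ell_\alpha^2\le-4\pi^2 .$$
Hence $\tm<\infty$, and short meridians stay short.
Short curves are disjoint, so only finitely many meridians ever become short.
By the first paragraph, the length of one of them tends to zero as $t\to\tm$.
Integrating the displayed inequality gives its asymptotics.
\end{proof}

For the rest of this section we fix a flow line and make the following assumption.
Constants may depend on the flow line.

\begin{assump}\label{assump}
No meridian is ever short.
\end{assump}

Since $\VR$ is non-increasing, Theorem \ref{thm.BC} shows that $\|q\|_\infty$, $|\VR|$ and the volume of the $1$-neighborhood of the convex core are all bounded along the flow line.

\begin{lem}\label{lem.L2}
We have $\|q(X_t)\|_2\to0$ as $t\to\infty$.
\end{lem}
\begin{proof}
By \eqref{eq.var}, $\|q(X_t)\|_2^2$ is integrable, so it suffices to show that it is uniformly continuous.
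Represent the flow line by the metrics $g_t$.
As their area form is constant, it is enough to show that the pointwise norm of $q$ at $x\in\partial N$ is uniformly continuous in $t$, uniformly in $x$.

Let $t_n-s_n\to0$ and $x_n\in\partial N$.
Let $f_n,\hat f_n$ be the covering maps from the unit disk to $\Omega$ at times $t_n,s_n$, with the origin lying over $x_n$.
Normalize them by M\"obius maps to have the $2$-jet of the identity at $0$.
Their Schwarzian derivatives are locally bounded, so along a subsequence they converge to locally univalent maps $f,\hat f$.
The identity of $\partial N$ is $e^{C|t_n-s_n|}$-quasiconformal from $g_{t_n}$ to $g_{s_n}$.
Hence $\hat f_n\circ A_n=B_n\circ f_n$, where $A_n$ and $B_n$ are quasiconformal maps of the disk and of the sphere, $A_n(0)=0$, and the dilatations tend to $1$.
In the limit $\hat f\circ A=B\circ f$, for a rotation $A$ and a M\"obius map $B$.
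Thus $|Sf(0)|=|S\hat f(0)|$, as required.
\end{proof}

\subsection{Clusters of short curves}
\begin{defi}
Let $\alpha$ be short, and normalize a lift of $\alpha$ as above, so that its endpoints are $0$ and $\infty$.
The {\em cluster} of $\alpha$ is the set of all lifts to $\Omega$ of short geodesics which have these endpoints.
We consider clusters up to the action of $\Gamma$.
\end{defi}

Let $\gamma_0$ generate the stabilizer of $\{0,\infty\}$ in $\Gamma$, with $\gamma=\gamma_0^\nu$ and $\nu\geq1$.
The members of the cluster project to simple closed curves in $\C^*/\langle\gamma_0\rangle$ which are disjoint or equal, and hence parallel.
So they all have stabilizer $\langle\gamma\rangle$ and give the same number $w$.
A short curve which contributes to the cluster contributes exactly $\nu$ members.

\begin{notation*}
We write $k$ for the number of members, and $m_j,a_j$ $(1\le j\le k)$ for their invariants. We put
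$$\sigma=\sum_jm_j,\qquad b=\re w-\sigma .$$
\end{notation*}

The $k$ collars embed disjointly in $T$, and therefore
\begin{equation}\label{eq.area}
\re w\geq\sum_j(m_j-1).
\end{equation}
The next lemma says that they almost fill $T$. This is where the volume bound is used.

\begin{lem}\label{lem.fill}
The numbers $k$ and $|b|$ are bounded over all times and all clusters.
\end{lem}
\begin{proof}
If $\nu\geq3$, then \eqref{eq.area} gives $|2m_\alpha/w|\le3/4$, and so $\re a_\alpha>0$ by \eqref{eq.model}.
Such a curve stays short forever, so there are only finitely many of them.
Thus $\nu$ and $k$ are bounded.
Also $b\geq-k$ by \eqref{eq.area}.

For the upper bound, let $J$ be the image of $\Lambda\setminus\{0,\infty\}$ in the circle $\R/(\re w)\Z$ under $\im\zeta$.
A gap of $J$ of length $l\geq m_0$ gives an annulus of modulus $l$ in $\Omega/\langle\gamma\rangle$.
Its core is homotopic there to a geodesic of length at most $\pi/l$, which comes from a member of the cluster.
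Disjoint annuli homotopic to the $j$-th member have total modulus at most $m_j$.
So these gaps have total length at most $\sigma$.
Choose limit points $\zeta_1,\dots,\zeta_n$ whose images form a maximal $1$-separated subset of $J$.
Then $b\le2(m_0+1)n$, and it remains to bound $n$.

In the upper half space, consider the points
$$P(\zeta)=\big(e^{\LL\zeta},\ R_0|\LL|\,|e^{\LL\zeta}|\big).$$
Each $P(\zeta_i)$ lies on the geodesic from a limit point to $\infty$, hence in the convex hull of $\Lambda$.
Let $B_i$ be the ball of radius $1/(8R_0)$ about it.
By the choice of $m_0$ we have $R_0|\LL|\le1$.
Thus the path $s\mapsto P(\zeta+s)$ has speed at most $2/R_0$, and $\gamma$ moves each point of $B_i$ by less than $4/R_0$.
So the balls $B_i$ lie in the Margulis tube of $\gamma$, which is precisely invariant under $\langle\gamma_0\rangle$.

Now consider the map $(p,\tau)\mapsto\LL^{-1}\log p\in\C/iw\Z$.
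At distance $\varrho$ from the axis, its derivative has norm $1/(|\LL|\sinh\varrho)$.
This equals $R_0$ at $P(\zeta_i)$, where $\sinh\varrho\geq1$, so it is at most $2R_0$ on $B_i$.
Hence $\gamma^jB_i$ is mapped into the disk of radius $1/4$ about $\zeta_i+j$.
These disks are pairwise disjoint for $1\le i\le n$ and $j\in\Z$.
It follows that the $B_i$ are disjoint, and that their union maps at most $\nu$-to-one into the $1$-neighborhood of the convex core.
This neighborhood has bounded volume, so $n$ is bounded.
\end{proof}

\begin{lem}\label{lem.ode}
For every cluster, we have
\begin{align}
\frac d{dt}\log m_j&=\frac12-2m_j^2\re(w^{-2})+O(e^{-m_j}),\label{eq.m}\\
\dot w&=\frac\sigma2-\frac{2}{\bar w^{2}}\sum_jm_j^3+O(1).\label{eq.w}
\end{align}
\end{lem}
\begin{proof}
The first formula combines \eqref{eq.var} and \eqref{eq.model}.

Lift $\mu=-\bar q/\rho^2$ to $\Omega$, extend it by zero, and write it in the coordinate $\zeta$.
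The variation of the period of a torus is $\dot w=-2\int_T\mu$, where the integral is taken with respect to Euclidean area.
The part $\{h\geq2\}$ of the $j$-th collar has area at least $m_j-4$ in $T$.
So the complement of these parts has area at most $b+4k$, and contributes $O(1)$.
By Lemma \ref{lem.model}, the $j$-th part contributes
$$2\int_{h\geq2}\frac{\overline{q(z)}}{\rho^2}\,\varphi'(z)^2\,dx\,dy=2\bar a_j\int_{h\geq2}\cos^2(\pi y/m_j)\,dy+O(1)=m_j\bar a_j+O(1).$$
Substituting \eqref{eq.model} gives \eqref{eq.w}.
\end{proof}

\subsection{Limits of the Schwarzian derivatives}
We can now justify the model of sectors from the introduction.

\begin{prop}\label{prop.flat}
There is a finite set $\B$ of disjoint simple closed curves with the following properties.
\begin{enumerate}
\item Each $\alpha\in\B$ is eventually short, with a cluster of constant size $k\geq3$, and $a_\alpha\to\frac12-\frac2{k^2}$. In particular $\ell_\alpha\to0$.
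\item The maximum of $|a_\alpha|$ over the short curves $\alpha\notin\B$ tends to zero.
\item If $\alpha\notin\B$ and $\ell_\alpha\to0$, then the cluster of $\alpha$ eventually has size $2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $D$ be large. The constants below do not depend on $D$.
By Lemmas \ref{lem.collar} and \ref{lem.L2}, there is $t_D$ such that
\begin{equation}\label{eq.small}
|a_\alpha|\le1/D\quad\text{whenever }t\geq t_D\text{ and }m_0\le m_\alpha\le D+1 .
\end{equation}
We consider only times $t\geq t_D$.
Call a cluster {\em deep} if $|w|\geq D$.
By \eqref{eq.area}, the bound \eqref{eq.small} applies to all members of a cluster with $|w|\le D$.

If a member of any cluster has $m_j\le D+1$, then \eqref{eq.small} and \eqref{eq.model} give $|1-4m_j^2/w^2|\le1/2$, and so $|w|\le3m_j$.
Therefore all members of a deep cluster satisfy $m_j\geq D/3>m_0$.
A curve can enter or leave a cluster only when its $m_j$ equals $m_0$.
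Hence a cluster keeps the same members for as long as it is deep.

For a deep cluster, put
$$\eta=\frac{\im w}{\re w},\qquad r=\log\frac{\max m_j}{\min m_j}.$$
From $\dot\eta=\im(\dot w\bar w)/(\re w)^2$ and \eqref{eq.w}, we get
$$\dot\eta=-\left(\frac{\sigma}{2\re w}+\frac{2\sum m_j^3}{|w|^2\re w}\right)\eta+O\left(\frac{1+|\eta|}{\re w}\right).$$
Since $\re w=\sigma+O(1)$ and $\sigma\geq D/3$, it follows that
\begin{equation}\label{eq.eta}
\frac d{dt}|\eta|\le-\frac14|\eta|+\frac C\sigma
\end{equation}
for almost every time.
When $|\eta|\le1/2$, we have $\re(w^{-2})\geq c\,(\max m_j)^{-2}$ for a constant $c>0$.
Then \eqref{eq.m} gives
\begin{equation}\label{eq.r}
\dot r\le-c(1-e^{-2r})+Ce^{-\min m_j}.
\end{equation}
Note also that if $\eta$ and $r$ are $O(1/D)$, then $m_j/w=1/k+O(1/D)$, and so
\begin{equation}\label{eq.sector}
a_j=\frac12-\frac2{k^2}+O(1/D).
\end{equation}

Let $I\subset[t_D,\infty)$ be a maximal interval on which a cluster is deep.
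Suppose first that $I$ starts after $t_D$.
At its left endpoint $|w|=D$, so \eqref{eq.small} and \eqref{eq.model} give $(2m_j/w)^2=1+O(1/D)$.
As $\re w>0$, this means $2m_j/w=1+O(1/D)$.
Hence $\eta$ and $r$ are $O(1/D)$ there, and comparing \eqref{eq.small} with \eqref{eq.sector} shows that $k=2$.
By \eqref{eq.eta} and \eqref{eq.r}, the estimate \eqref{eq.sector} persists on all of $I$.

Only finitely many intervals start at $t_D$, and we may wait until the bounded ones have ended.
If $I=[t_D,\infty)$, then first $\eta$ and next $r$ become $O(1/D)$, by \eqref{eq.eta} and \eqref{eq.r}.
So \eqref{eq.sector} eventually holds.
Here $k\neq1$, since otherwise $m_1$ would decay exponentially.

We have shown that, after some time, every deep cluster has $k\geq2$ and satisfies \eqref{eq.sector}.
Those with $k\geq3$ form a fixed finite list, and their lengths decay exponentially.
Fix one large value $D_0$, and let $\B$ be the set of curves in this list.
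For $D\geq D_0$, the curves of $\B$ eventually lie in deep clusters, and every cluster which is deep for $D$ is deep for $D_0$.
So the list does not depend on $D$.
Letting $D\to\infty$ in \eqref{eq.small} and \eqref{eq.sector} proves (1) and (2).
A curve as in (3) eventually lies in a deep cluster which is not in the list, so this cluster has size $2$.
\end{proof}

Combining this with Lemmas \ref{lem.collar} and \ref{lem.L2}, we obtain the following.

\begin{coro}\label{coro.flat}
We have $\limsup_{t\to\infty}\|q(X_t)\|_\infty<1/2$.
If $t_n\to\infty$ and the distance from $x_n\in X_{t_n}$ to the geodesics of $\B$ tends to infinity, then $\|q(x_n)\|\to0$.
\end{coro}

\begin{proof}[Proof of Theorem \ref{thm.disk}]
Suppose that Assumption \ref{assump} holds.
Then $\tm=\infty$ by Proposition \ref{prop.meridian}, and $\partial N$ is incompressible by Corollary \ref{coro.flat} and Theorem \ref{thm.Nehari}.
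If the assumption fails, then $\partial N$ is compressible, and Proposition \ref{prop.meridian} gives the remaining claims.
\end{proof}

\section{Geometric decomposition via renormalized volume}\label{sec.main}
We now suppose that $\partial N$ is incompressible, and fix a flow line.
Assumption \ref{assump} holds trivially.
By Corollary \ref{coro.flat} and Theorem \ref{thm.Nehari}, there is $K$ such that
\begin{equation}\label{eq.compare}
K^{-1}\ell_\alpha(X_t)\le L_\alpha(X_t)\le K\ell_\alpha(X_t)
\end{equation}
for all large $t$ and all closed curves $\alpha$ on $\partial N$.

\subsection{Pinching of the window frame}
\begin{lem}\label{lem.bounded}
Every closed curve which is homotopic into $\F$ or into $\partial N\setminus\F$ has bounded length along the flow line. Moreover $\B\subset\F$.
\end{lem}
\begin{proof}
For curves of $\F$ and curves in window surfaces, use (W2) and Theorem \ref{thm.mono}.
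For curves on acylindrical pieces, use Theorem \ref{thm.bounded} and \eqref{eq.compare}.

Let $\alpha\in\B$.
The members of its cluster lie in distinct components of $\Omega$, since a simply connected component contains at most one $\gamma$-invariant geodesic.
By (W1), $\alpha$ lies in $\F$ or is non-peripheral in a window surface.
In the second case $\alpha$ is crossed by a closed curve of that surface, whose length is bounded.
By the collar lemma, this contradicts $\ell_\alpha\to0$.
\end{proof}

\begin{prop}\label{prop.pinch}
For every $\alpha\in\F$, we have $\ell_\alpha(X_t)\to0$.
\end{prop}
\begin{proof}
Suppose that $\ell_\alpha(X_{t_n})$ is bounded below for some $t_n\to\infty$.
Let $\alpha'\in\F$ be joined to $\alpha$, by an element $\gamma$ which preserves the components $\Omega_1$ and $\Omega_2$.
By Lemma \ref{lem.bounded} and \eqref{eq.compare}, we may assume that $\ell_\alpha$, $\ell_{\alpha'}$ and $L_\alpha=L_{\alpha'}$ converge to positive limits along $t_n$.
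In particular $\alpha,\alpha'\notin\B$.
By the collar lemma, their distance to $\B$ tends to infinity.

Normalize so that $\gamma(p)=\kappa_np$ at time $t_n$. We may assume that $\kappa_n\to\kappa$ with $|\kappa|>1$.
Let $f_{j,n}:\HH\to\Omega_j$ be Riemann maps which conjugate the dilations by $e^{\ell_\alpha}$ and $e^{\ell_{\alpha'}}$ to $\gamma$.
Moving the base points along the axes and rotating the plane, we may assume that $f_{1,n}(i)=i$ and $|f_{2,n}(i)|=1$.
These univalent maps omit $0$ and $\infty$, so a subsequence converges.
The limits are non-constant by equivariance, and they are M\"obius by Corollary \ref{coro.flat}.
They conjugate expanding dilations to $p\mapsto\kappa p$, so they are $z\mapsto z$ and $z\mapsto\lambda z$ with $|\lambda|=1$.
Their images are disjoint, so $\lambda=-1$.
Thus every compact subset of the lower half plane lies in $\Omega_2$ for large $n$.

Consider the Fuchsian groups which uniformize $\Omega_1/\mathrm{Stab}(\Omega_1)$ through $f_{1,n}$.
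The injectivity radius at $i$ is bounded below, so a subsequence converges geometrically to a group of finite coarea.
This group contains a hyperbolic element $\beta$ whose axis crosses the imaginary axis.
Let $\beta_n\to\beta$ be elements of the approximating groups.
The corresponding elements $f_{1,n}\beta_nf_{1,n}^{-1}$ of the Kleinian groups also converge to $\beta$, and $\beta$ preserves the lower half plane.
So for large $n$ they send $-i\in\Omega_2$ into $\Omega_2$, and hence preserve both $\Omega_1$ and $\Omega_2$.
But the closed geodesic of $\beta_n$ crosses $\alpha$. This contradicts (W1).
\end{proof}

\subsection{Convergence of the pieces}
We use the following elementary fact.
Suppose that a sequence of representations converges, and that its conjugates by M\"obius maps $A_n$ converge to a non-elementary representation.
Then the sequence $(A_n)$ is bounded.

\begin{proof}[Proof of Theorem \ref{thm.main} (1)--(3)]
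By Lemma \ref{lem.bounded} and Proposition \ref{prop.pinch}, every sequence $t_n\to\infty$ has a subsequence along which $X_{t_n}$ converges to a surface $X_\infty$ whose nodes are exactly $\F$.
We show that $X_\infty$ does not depend on the sequence.

Let $F$ be a component of $\partial N\setminus\F$.
By Corollary \ref{coro.flat} and $\B\subset\F$, we have $q\to0$ on compact parts of $F$.
So the Riemann maps based in $F$ converge to the identity of $\HH$, after composition with M\"obius maps.
Hence the holonomy of $\pi_1(F)$ in $M(X_{t_n})$ converges up to conjugation to the Fuchsian group of $X_\infty|_F$.
In particular $L_\alpha(X_{t_n})\to\ell_\alpha(X_\infty)$ for closed curves $\alpha$ in $F$.

Suppose that $F$ is a window surface. Since $L_\alpha=L_{\iota\alpha}$, Theorem \ref{thm.mono} gives
\begin{equation}\label{eq.window}
\ell_\alpha(X_\infty)=\ell_{\iota\alpha}(X_\infty)=\frac12\inf_{t\geq0}\big(\ell_\alpha(X_t)+\ell_{\iota\alpha}(X_t)\big).
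\end{equation}
This determines $X_\infty$ on the window surfaces, and shows that it is $\iota$-invariant there.

Next let $G$ be an acylindrical piece.
By Theorem \ref{thm.bounded}, we may assume that the holonomies of $\pi_1(G)$ converge.
The limit $\rho_\infty$ is discrete and faithful, by the theorem of Chuckrow and J{\o}rgensen.
Consider the components $\tilde F$ of the preimage of $\partial_0G$ in the universal cover $\tilde G\subset\tilde N$.
They lie on distinct components of $\partial\tilde N$.
Indeed, each lift of a frontier annulus separates $\tilde N$, and its two edges lie on distinct components of $\partial\tilde N$.
So the $\tilde F$ correspond to distinct components of $\Omega$.

By the fact recalled above, we may pass to a subsequence so that the Riemann maps of all these components converge to M\"obius maps.
Their images are pairwise disjoint round disks $D_{\tilde F}$, infinitely many in number, which $\rho_\infty$ permutes equivariantly.
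Remove from $\HH^3$ the open half spaces over these disks, and take the quotient by $\rho_\infty$.
We get a complete hyperbolic manifold with totally geodesic boundary, whose fundamental group and boundary subgroups are those of $(G,\partial_0G)$.
Its double is a complete hyperbolic manifold with fundamental group $\pi_1(DG)$.
This group is non-abelian and has Euler characteristic zero.
So a compact core of the double has only torus boundary components, and the double has finite volume.
By Mostow-Prasad rigidity, $\rho_\infty$ is the holonomy of the metric in (W3), the orientation being fixed by that of the boundary.
This determines $\rho_\infty$ and $X_\infty|_{\partial_0G}$.

We have proved (1) and (3).
By (1), $\ell_\alpha(X_t)$ tends to zero if $\alpha\in\F$, to infinity if $\alpha$ crosses $\F$, and to a positive limit otherwise.
Thus (2) follows from \eqref{eq.compare}.
\end{proof}

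For $N=S\times[0,1]$ the frame is empty, and Corollary \ref{coro.qf} (2) follows from \eqref{eq.window}.

\subsection{The limit of the volume and the rates of pinching}
\begin{proof}[Proof of Theorem \ref{thm.main} (4)]
By Theorem \ref{thm.Nehari}, $\VR$ is Lipschitz for the WP metric, so it extends continuously to the completion.
Let $\mathcal Z$ be the set of surfaces with nodes $\F$ which are $\iota$-invariant on the window surfaces, and agree with the totally geodesic structures elsewhere.
Every flow line converges to a point of $\mathcal Z$, and $\VR$ is non-increasing along it.
So it suffices to show that $\VR$ is constant on $\mathcal Z$.

Suppose that $X^n\to Z\in\mathcal Z$. We claim that $q(X^n)\to0$ on compact parts of each window surface $F$.
The group $\pi_1(F)$ preserves two components of $\Omega$.
Each of the two sequences of Riemann maps, suitably normalized, subconverges to a univalent map, and the holonomies of $\pi_1(F)$ converge with it.
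By the fact recalled above, one normalization serves for both.
Hence the limit group has two disjoint invariant domains, with quotients $Z|_F$ and $Z|_{\iota F}$.
These are surfaces of finite type whose punctures are parabolic, so the domains are components of the domain of discontinuity.
By Maskit \cite{Maskit}, a finitely generated Kleinian group with two invariant components is quasi-Fuchsian.
Its two marked boundary surfaces are mirror images, so it is Fuchsian.
The limit maps are therefore M\"obius, which proves the claim.

Any two points of $\mathcal Z$ are connected by a path $Z_s$ $(0\le s\le1)$ in $\mathcal Z$ given by Beltrami coefficients $s\mu$, where $\mu$ is $\iota$-symmetric and has compact support in the window surfaces.
Open the nodes by plumbing, away from this support.
We obtain paths $X^n_s$ in $\T(\partial N)$, given by the same Beltrami coefficients, with $X_s^n\to Z_s$.
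The derivative $\frac d{ds}\VR(X^n_s)$ is uniformly bounded, and it tends to zero for each $s$ by the claim.
By dominated convergence, $\VR(Z_0)=\VR(Z_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main} (5)]
Let $\alpha\in\F$ be represented by $\gamma$.
A component of $\Omega$ which is preserved by a power of $\gamma$ contains a unique invariant geodesic.
By \eqref{eq.compare}, its projection is eventually short.
Hence the cluster of $\alpha$ eventually has size $k(\alpha)$.
If $k(\alpha)\geq3$, then $\alpha\in\B$, and the claim follows from Proposition \ref{prop.flat} and \eqref{eq.var}.

Let $k(\alpha)=2$. Then $a_1,a_2\to0$, and so $\dot\sigma/\sigma$, $\eta$ and $r$ tend to zero.
Multiplying \eqref{eq.eta} and \eqref{eq.r} by $\sigma$, we see that $\sigma|\eta|$ and $\sigma r$ are bounded.
Thus $m_1-m_2$ and $\im w$ are bounded, and
$$m_1^3+m_2^3=\frac{\sigma^3}4+O(\sigma),\qquad\re(w^{-2})=\frac1{\sigma^{2}}-\frac{2b}{\sigma^3}+O(\sigma^{-4}).$$
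Now \eqref{eq.m} gives $\dot\sigma=b+o(1)$.
By Lemma \ref{lem.fill}, it remains to show that $\liminf b>0$.

Let $\Omega_1,\Omega_2$ be the two components preserved by $\gamma$.
Suppose that $\alpha$ has window surfaces on both sides.
Then the two corresponding subgroups containing $\gamma$ both preserve $\Omega_1$ and $\Omega_2$.
Together they generate an element whose geodesic crosses $\alpha$, contrary to (W1).
So $\gamma\in\pi_1(G)$ for an acylindrical piece $G$.

Normalize so that the holonomy of $\pi_1(G)$ converges.
Then $\gamma$ tends to a parabolic element, and $d\zeta$ tends to the differential of a M\"obius coordinate in which this element is the translation by $1$.
Take a small closed disk inside a round disk $D_{\tilde F}$ which comes from a third component of $\Omega$.
For large $t$ it embeds in $T$, misses the images of $\Omega_1$ and $\Omega_2$, and has area bounded below.
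The images of $\Omega_1$ and $\Omega_2$ have areas at least $m_1$ and $m_2$.
Hence $b=\re w-m_1-m_2$ is bounded below by a positive constant.
\end{proof}

\section{Questions}\label{sec.q}
Theorem \ref{thm.disk} describes only the first singularity of the flow.
\begin{question}
Does $X_t$ converge to a noded surface as $t\to\tm<\infty$? Is there a canonical way to continue the flow from there?
\end{question}
Theorem \ref{thm.main} gives a canonical hyperbolic structure on each window, which depends on the starting point.
\begin{question}
Is the point $Z$ of Corollary \ref{coro.qf} at bounded WP distance from the WP geodesic connecting $X$ and $Y$?
\end{question}
Finally, the distance $d_R$ of \cite{Masai} is a supremum of differences of renormalized volumes, so Corollary \ref{coro.qf} does not apply to it directly.
\begin{question}
Do gradient flows of length functions contract $d_R$?
\end{question}

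\begin{thebibliography}{BBB23}
\bibitem[AW62]{AW} L. Ahlfors and G. Weill, {\em A uniqueness theorem for Beltrami equations}, Proc. Amer. Math. Soc. 13 (1962).
\bibitem[BS51]{BS} S. Bergman and M. Schiffer, {\em Kernel functions and conformal mapping}, Compositio Math. 8 (1951).
\bibitem[Ber70]{Bers} L. Bers, {\em On boundaries of Teichm\"uller spaces and on Kleinian groups I}, Ann. of Math. 91 (1970).
\bibitem[BBB19]{BBB1} M. Bridgeman, J. Brock and K. Bromberg, {\em Schwarzian derivatives, projective structures, and the Weil-Petersson gradient flow for renormalized volume}, Duke Math. J. 168 (2019).
\bibitem[BBB23]{BBB2} M. Bridgeman, J. Brock and K. Bromberg, {\em The Weil-Petersson gradient flow of renormalized volume and 3-dimensional convex cores}, Geom. Topol. 27 (2023); arXiv:2003.00337.
\bibitem[BBV23]{BBP} M. Bridgeman, K. Bromberg and F. Vargas Pallete, {\em Convergence of the gradient flow of renormalized volume to convex cores with totally geodesic boundary}, Compos. Math. 159 (2023).
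\bibitem[BC05]{BC1} M. Bridgeman and R. Canary, {\em Bounding the bending of a hyperbolic 3-manifold}, Pacific J. Math. 218 (2005).
\bibitem[BC17]{BC2} M. Bridgeman and R. Canary, {\em Renormalized volume and the volume of the convex core}, Ann. Inst. Fourier 67 (2017).
\bibitem[Bus92]{Buser} P. Buser, {\em Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.
\bibitem[CM04]{CM} R. Canary and D. McCullough, {\em Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups}, Mem. Amer. Math. Soc. 172 (2004).
\bibitem[JS79]{JS} W. Jaco and P. Shalen, {\em Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979).
\bibitem[Joh79]{Joh} K. Johannson, {\em Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.
\bibitem[KK06]{KK} O. Kenneth and I. Klich, {\em Opposites attract: a theorem about the Casimir force}, Phys. Rev. Lett. 97 (2006).
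\bibitem[KM81]{KM} I. Kra and B. Maskit, {\em Remarks on projective structures}, in Riemann surfaces and related topics, Ann. of Math. Stud. 97, 1981.
\bibitem[KS08]{KS} K. Krasnov and J.-M. Schlenker, {\em On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).
\bibitem[Mas21]{Masai} H. Masai, {\em Compactification and distance on Teichm\"uller space via renormalized volume}, arXiv:2108.06059.
\bibitem[Mas70]{Maskit} B. Maskit, {\em On boundaries of Teichm\"uller spaces and on Kleinian groups II}, Ann. of Math. 91 (1970).
\bibitem[Mas76]{Masur} H. Masur, {\em The extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).
\bibitem[MS88]{MS} J. Morgan and P. Shalen, {\em Degenerations of hyperbolic structures III}, Ann. of Math. 127 (1988).
\bibitem[Neh49]{Nehari} Z. Nehari, {\em The Schwarzian derivative and schlicht functions}, Bull. Amer. Math. Soc. 55 (1949).
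\bibitem[Sch13]{Sch} J.-M. Schlenker, {\em The renormalized volume and the volume of the convex core of quasifuchsian manifolds}, Math. Res. Lett. 20 (2013).
\bibitem[Sto07]{Storm} P. Storm, {\em Hyperbolic convex cores and simplicial volume}, Duke Math. J. 140 (2007).
\bibitem[TT03]{TT} L. Takhtajan and L.-P. Teo, {\em Liouville action and Weil-Petersson metric on deformation spaces, global Kleinian reciprocity and holography}, Comm. Math. Phys. 239 (2003).
\bibitem[Thu86]{Thu} W. Thurston, {\em Hyperbolic structures on 3-manifolds III: deformations of 3-manifolds with incompressible boundary}, arXiv:math/9801058.
\bibitem[Tro92]{Tromba} A. Tromba, {\em Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.
\bibitem[Wan19]{Wang} Y. Wang, {\em Equivalent descriptions of the Loewner energy}, Invent. Math. 218 (2019).
\bibitem[Wol87]{Wol} S. Wolpert, {\em Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987).
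\end{thebibliography}
\end{document}
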